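\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Generic regularity of dead cores]{Generic regularity of dead cores\\ in the Alt--Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<\gamma<2$, and let $u$ be the nonnegative solution of $\Delta u=u^{\gamma-1}$ in a smooth bounded domain of $\R^n$ with positive boundary values $g$. The free boundary $\partial\{u>0\}$ can have a singular set of dimension $n-1$. We prove that it is a smooth hypersurface for an open and dense set of data $g$, in every dimension if $\gamma\le 3/2$, and for every $\gamma$ if $n\le 7$. In the remaining cases we show that the singular set is generically $\cH^{n-7}$-null.
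\end{abstract}

\maketitle

\section{Introduction and main results}

Schaeffer's conjecture \cite{Sc} asserts that the free boundary in the obstacle problem is smooth for generic data. It was proved in the plane by Monneau \cite{Mo}, and in dimensions three and four by Figalli, Ros-Oton and Serra \cite{FRS}. There are theorems of the same kind, also in low dimensions, for minimal hypersurfaces and for the Bernoulli problem; see \cite{CMSW, FY1, FY2, HS, LW}.

We will study this question for the Alt--Phillips equation \cite{AP}
\begin{equation}\label{eq}
\Delta u=u^{q},\qquad u\ge 0,\qquad q=\gamma-1,\qquad 1<\gamma<2.
\end{equation}
Its solutions are the local minimizers of $\int \frac12|\nabla u|^2+\frac1\gamma u^\gamma$. They describe a reaction of order $q$, and the set $\{u=0\}$ is known as the dead core \cite{BSS}. The boundary of the dead core may be singular along a whole hypersurface (Example \ref{annulus}). The best generic result that we know of for the Alt--Phillips problem is due to Fern\'andez-Real and Yu \cite{FY1}. It lowers the dimension of the singular set by one, and in \cite{FY2} they leave further improvement as an open question. We will lower it by at least six for every $\gamma\in(1,2)$, and remove the singular set in all dimensions when $\gamma\le 3/2$.

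Put $\beta=2/(1-q)>2$ and $c_m=(\beta(\beta+m-2))^{-\beta/2}$, so that $c_m|x|^\beta$ solves \eqref{eq} in $\R^m$. If $x_0$ is an interior point of the domain of a solution $u$ and $x_0\in\partial\{u>0\}$, a \emph{blow-up} of $u$ at $x_0$ is a limit of the functions
$$
u_r(x)=r^{-\beta}u(x_0+rx)
$$
along a sequence $r\to0$. The point $x_0$ is \emph{regular} if some blow-up is a half-space solution $c_1(x\cdot e)_+^\beta$, $|e|=1$, and \emph{singular} otherwise. Near a regular point the free boundary is a $C^\infty$ hypersurface. We write $\Sigma(u)$ for the set of singular points.

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is a bounded domain with smooth boundary. Let $X=C(\partial\Omega)$ and $X_+=\{g\in X: g>0\}$, and let $u_g$ be the solution of \eqref{eq} in $\Omega$ with boundary values $g\in X_+$. By a \emph{random datum} we will mean a series
$$
g=g_0+\sum_{i\ge1}\xi_i g_i ,
$$
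where the $\xi_i$ are independent and uniformly distributed in $[-1,1]$, $g_0\in X_+$, $g_1$ is a nonzero constant, the functions $g_1,g_2,\dots$ span a dense subspace of $X$, and $\sum_{i\ge1}\|g_i\|_\infty<\min g_0$. Finally, set
$$
m_\gamma=\min\{m\in\mathbb N: m\ge4,\ m(2\gamma-3)\ge1\},\qquad n_\gamma=m_\gamma+3 .
$$
Thus $n_\gamma\ge7$ always, and $m_\gamma=n_\gamma=\infty$ if $\gamma\le3/2$.

\begin{theorem}\label{main}
Let $1<\gamma<2$, and let $\cG$ be the set of all $g\in X_+$ such that
\begin{enumerate}
\item $\Sigma(u_g)=\emptyset$, in the case $n\le n_\gamma$;
\item $\cH^{n-n_\gamma}(\Sigma(u_g))=0$, in the case $n>n_\gamma$.
\end{enumerate}
Then every random datum belongs to $\cG$ almost surely. The set $\cG$ is a dense $G_\delta$ subset of $X_+$, and it is open if $n\le n_\gamma$.
\end{theorem}

In particular we have the following analogue of Schaeffer's conjecture. It applies to the equation $\Delta u=\sqrt u$ in every dimension.

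\begin{corollary}\label{cor}
Assume that $1<\gamma\le3/2$, or that $1<\gamma<2$ and $n\le7$. Then, for an open and dense set of positive functions $g\in C^\infty(\partial\Omega)$, the dead core of $u_g$ is either empty or a compact $n$-manifold with $C^\infty$ boundary.
\end{corollary}

For $n>n_\gamma$ we do not know whether the singular set is generically empty.

Theorem \ref{main} will be deduced from two statements, both valid for all $n$ and all $\gamma\in(1,2)$. The first one deals with the singular points at which the blow-up is unique.

\begin{theorem}\label{unique}
For every random datum there is a Borel set $\cB\subset X_+$ of probability zero such that, if $g\in X_+\setminus\cB$, then $u_g$ has no singular point with a unique blow-up.
\end{theorem}

The second one is a theorem of Morse--Sard type for the remaining points. It needs only one parameter.

\begin{theorem}\label{nonunique}
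Let $g\in X_+$. For almost every $t>-\min g$, the set of singular points at which $u_{g+t}$ has more than one blow-up is empty if $n\le n_\gamma$, and is $\cH^{n-n_\gamma}$-null if $n>n_\gamma$.
\end{theorem}

Section 2 contains the linear theory and the facts about blow-ups that we need. Theorems \ref{unique} and \ref{nonunique} are proved in Sections 3 and 4, and combined in Section 5. In Section 6 we give two examples and indicate where the techniques come from.

\section{Some tools}

A \emph{solution} will always be a solution of \eqref{eq}; solutions are of class $C^2$, and smooth where they are positive. A \emph{cone} is a nonzero solution in $\R^n$ which is homogeneous of degree $\beta$. It is \emph{singular} if it is not a half-space solution. We begin by recalling the basic regularity theory. For (1) see \cite{AP}, for (2) see \cite{AP, We}, and for (3) see \cite{AP, DS} together with \cite{RR}.

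\begin{theorem}\label{known}
Let $u$ be a bounded solution in $B_1$.
\begin{enumerate}
\item If $u(0)=0$ then $u(x)\le C|x|^\beta$ in $B_{1/2}$, where $C=C(n,\gamma,\sup u)$.
\item If $0\in\partial\{u>0\}$ then the $u_r$ are precompact in $C^2_{\rm loc}(\R^n)$ as $r\to0$, and every blow-up is a cone.
\item If $u$ is sufficiently close in $L^\infty(B_1)$ to a half-space solution, then $\{u=0\}\cap B_{1/2}$ is nonempty and is the part of $B_{1/2}$ lying on one side of a $C^\infty$ graph. All free boundary points in $B_{1/2}$ are regular.
\end{enumerate}
\end{theorem}

The comparison principle holds for \eqref{eq}. It gives $|u_g-u_{\tilde g}|\le\|g-\tilde g\|_\infty$. Comparison with $c_n|\cdot-x|^\beta$ also shows that, if $z\in C(\overline{B_r(x)})$ and $\Delta z\ge z^q$ in $\{z>0\}$, then
\begin{equation}\label{nondeg}
z\le c_nr^\beta\ \text{ on }\partial B_r(x)\quad\Longrightarrow\quad z(x)\le0 .
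\end{equation}
We fix the constant $\kappa=4^{-\beta}c_n$.

\begin{lemma}\label{pos}
Let $v$ be a solution in $B_1$, and let $w\in C(B_1)$ satisfy $w\ge0$ on $\{v=0\}$ and $\Delta w\le qv^{q-1}w$ in $\{v>0\}$. If $v-w\le\kappa$ in $B_1$, then $v\le w$ in $B_{1/2}$.
\end{lemma}
\begin{proof}
Let $z=v-w$. Where $z>0$ we have $v>0$, and by concavity of the $q$-th power
$\Delta z\ge(1-q)v^q+qv^{q-1}z\ge z^q$.
Apply \eqref{nondeg} with $r=1/4$.
\end{proof}

Given two solutions $u,\tilde u$ in an open set $D$, we define on $P=\{u+\tilde u>0\}$ the potential
$$
V=\int_0^1 q\big((1-\theta)u+\theta\tilde u\big)^{q-1}d\theta .
$$
It lies between $q\max(u,\tilde u)^{q-1}$ and $\max(u,\tilde u)^{q-1}$. A \emph{$(u,\tilde u)$-field} is a function $w\in C(D)$ which vanishes on $D\setminus P$ and satisfies $\Delta w=Vw$ in $P$. When $u=\tilde u$ we speak of a \emph{$u$-field}. Thus $\tilde u-u$ is a $(u,\tilde u)$-field, and $\partial_eu$ is a $u$-field. The absolute value of a field is subharmonic in $D$.

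Let $\cE$ be the completion of $C_c^\infty(P)$ for the scalar product $\langle f,\zeta\rangle_\cE=\int\nabla f\cdot\nabla\zeta+Vf\zeta$. If $w$ is a field and $\eta\in C^\infty_c(D)$, we may test the equation with $\eta^2w_\eps$, where $w_\eps=\operatorname{sign}(w)(|w|-\eps)_+$. This gives
$$
\int\eta^2\big(|\nabla w_\eps|^2+Vw_\eps^2\big)\le4\int w^2|\nabla\eta|^2 .
$$
Letting $\eps\to0$ we find that $\eta w\in\cE$. In particular $w\in H^1_{\rm loc}(D)$.

\begin{lemma}\label{compact}
Assume that $u_j\to u$ and $\tilde u_j\to u$ locally uniformly in $D$, and let $w_j$ be $(u_j,\tilde u_j)$-fields which are bounded in $L^2_{\rm loc}(D)$. Then a subsequence converges locally uniformly to a $u$-field.
\end{lemma}
\begin{proof}
The $w_j$ are locally uniformly bounded, by subharmonicity. By interior estimates a subsequence converges locally uniformly in $\{u>0\}$ to a solution of $\Delta w=qu^{q-1}w$. Let $u(x)=0$. By Theorem \ref{known}(1) there is $c>0$ such that, for each small $\rho$ and all large $j$, we have $V_j\ge c\rho^{-2}$ in $B_\rho(x)\cap P_j$. Comparison with the radial solution of $\Delta\zeta=c\rho^{-2}\zeta$ gives
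$\sup_{B_{\rho/2}(x)}|w_j|\le\theta\sup_{B_\rho(x)}|w_j|$, with $\theta<1$ independent of $\rho$. Hence $\limsup_j\sup_{B_\rho(x)}|w_j|\to0$ as $\rho\to0$, and the Lemma follows.
\end{proof}

\begin{lemma}\label{dirichlet}
Let $D$ be a smooth bounded domain, $u\in C(\overline D)$ a solution, and $h\in C(\partial D)$. There is a $u$-field $w$ with $|w|\le\|h\|_\infty$ which takes the value $h(x)$ continuously at each $x\in\partial D$ with $u(x)>0$. The modulus of continuity at $x$ depends only on $D$, $h$ and a positive lower bound for $u$ in a fixed neighborhood of $x$.

If $D=\Omega$ and $u=u_g$, this field is unique and depends linearly on $h$; we denote it by $\psi_h$. If $g_j,\tilde g_j\to g$ and $(\tilde g_j-g_j)/\eps_j\to h$ in $X$, then $(u_{\tilde g_j}-u_{g_j})/\eps_j\to\psi_h$ locally uniformly.
\end{lemma}
\begin{proof}
Treating $h_+$ and $h_-$ separately, we may assume that $h\ge0$. If $u^\eps$ is the solution with boundary values $u+\eps h$, then $(u^\eps-u)/\eps$ is a field with values in $[0,\|h\|_\infty]$. Its Laplacian is bounded, uniformly in $\eps$, wherever $u$ is bounded below. So the usual barriers control it near $x$, and Lemma \ref{compact} provides $w$. Uniqueness follows from the maximum principle. The last assertion follows from the same compactness argument and uniqueness.
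\end{proof}

The next lemma is a Runge-type theorem. It allows us to produce local perturbations by changing only the boundary values.

\begin{lemma}\label{runge}
Let $u=u_g$, and assume that $B_R\subset\Omega$ and $u(0)=0$. If $\rho$ is small enough, every $u$-field in $B_R$ lies in the closure of $\{\psi_h:h\in X\}$ in $L^2(B_\rho)$.
\end{lemma}
\begin{proof}
Let $f\in L^2(B_\rho)$ be orthogonal to every $\psi_h$. Take $D=\Omega$, and define $K\in\cE$ by $\langle K,\zeta\rangle_\cE=\int f\zeta$ for all $\zeta\in\cE$. Let $\eta\in C_c^\infty(\Omega)$ be equal to $1$ on $B_\rho$, and let $w$ be a $u$-field in a neighborhood of the support of $\eta$. Testing the equation for $K$ with $\eta w$, and the equation for $w$ with $\eta K$, we get
\begin{equation}\label{green}
\int fw=\int(w\nabla K-K\nabla w)\cdot\nabla\eta .
\end{equation}
In a collar of $\partial\Omega$ the potential is bounded, so $K$ and, for smooth $h$, also $\psi_h$ are of class $W^{2,p}$ up to $\partial\Omega$ for all $p<\infty$. If $\eta=1$ outside this collar, \eqref{green} becomes $\int_{\partial\Omega}h\,\partial_\nu K=0$. Thus $K=\partial_\nu K=0$ on $\partial\Omega$. By unique continuation for Schr\"odinger operators with locally bounded potential, $K$ vanishes on every component of $\{u>0\}\setminus\overline{B_\rho}$ which meets the collar.

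Let $G$ be any other component. Since $\partial G\subset\{u=0\}\cup\partial B_\rho$, the maximum principle and Theorem \ref{known}(1) give $u\le C\rho^\beta$ in $G$. By \eqref{nondeg}, applied to $u\mathbf 1_G$ in balls disjoint from $\overline{B_\rho}$, we obtain $G\subset B_{C'\rho}$. So for small $\rho$ the function $K$ vanishes outside $B_{R/2}$. Taking $\eta\in C_c^\infty(B_R)$ equal to $1$ near $\overline{B_{R/2}}$ in \eqref{green}, we see that $f$ is orthogonal to every $u$-field in $B_R$.
\end{proof}

Let now $U$ be a cone, and $\omega=\{U>0\}\cap\Sp^{n-1}$. Since $U$ is a positive solution of $-\Delta_{\Sp}U+U^{q-1}U=\beta(\beta+n-2)U$ in $\omega$, we have $\int|\nabla f|^2+U^{q-1}f^2\ge\beta(\beta+n-2)\int f^2$ for $f\in C_c^\infty(\omega)$. We multiply by $q$, and use $q\beta=\beta-2$ and $1-q=2/\beta$, to get
\begin{equation}\label{hardy}
\int_\omega|\nabla f|^2+qU^{q-1}f^2\ \ge\ (\beta-2)(\beta+n-2)\int_\omega f^2+\frac2\beta\int_\omega|\nabla f|^2 .
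\end{equation}
The closure of the form on the left has discrete spectrum. We write its distinct eigenvalues as $d_j(d_j+n-2)$ with $0<d_1<d_2<\cdots$, and call the $d_j$ the \emph{degrees} of $U$. By \eqref{hardy} there is $\alpha_0=\alpha_0(n,\gamma)>0$ such that
\begin{equation}\label{lowest}
d_1>\beta-2+\alpha_0 .
\end{equation}

If $w$ is a $U$-field in $B_1$, then $w(r\,\cdot)$ is in the domain of this form for almost every $r$, and we can separate variables. As $w$ is bounded near $0$, we obtain an expansion $w=\sum_jw_j$ which is orthogonal on every sphere, with $w_j$ homogeneous of degree $d_j$. Each $w_j$ is a $U$-field: the first is the limit of $r^{-d_1}w(r\,\cdot)$, so Lemma \ref{compact} applies, and we may subtract it and repeat. Writing $\|w\|_r^2$ for the mean of $w^2$ over $B_r$, we have
\begin{equation}\label{expansion}
\|w\|_r^2=\sum_j\|w_j\|_1^2\,r^{2d_j}.
\end{equation}

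\begin{lemma}\label{cones}
Every cone is convex. The zero set of a singular cone $U$ is a proper linear subspace, and $U$ is invariant under translations along it.
\end{lemma}
\begin{proof}
In $\{U>0\}$ we have
\begin{equation}\label{second}
\Delta U_{ee}-qU^{q-1}U_{ee}=-q(1-q)U^{q-2}U_e^2\le0 .
\end{equation}
The negative part $f$ of $U_{ee}$ is continuous and homogeneous of degree $\beta-2$, and it vanishes on $Z=\{U=0\}$ by Theorem \ref{known}(1). Test \eqref{second} on the sphere with $(f-\eps)_+$, use \eqref{hardy}, and let $\eps\to0$. We get
$(\beta-2)(\beta+n-2)\int f^2\le(\beta-2)(\beta+n-4)\int f^2$,
so $f=0$ and $U$ is convex.

If $Z$ is a subspace, convexity gives the invariance. Otherwise there is $e\notin Z$ with $-e\in Z$. Then $U_e\ge0$ and $U_e\not\equiv0$. The set $\omega$ is connected, because any point of $\{U>0\}$ can be moved in the direction $e$, inside $\{U>0\}$, until it enters a small conical neighborhood of $e$. So the first eigenvalue is simple, and $U_e$ is a first eigenfunction. All the partial derivatives of $U$ are fields of the same degree, hence multiples of $U_e$. Therefore $U$ depends on one variable only, and is a half-space solution.
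\end{proof}

We call the zero set of a singular cone its \emph{spine}, and the codimension $m$ of the spine its \emph{rank}. We use coordinates $x=(x',y)\in\R^m\times\R^{n-m}$ in which $U=U(x')$. If $m=1$ then $U=c_1|x_1|^\beta$. Lemma \ref{cones} has the following consequence:
\begin{equation}\label{nocone}
\begin{gathered}
\text{if $x_0\in\Sigma(u)$, then $\{u=0\}$ contains no}\\
\text{truncated open cone with vertex $x_0$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{low}
Let $U$ be a singular cone of rank $m$. There is a homogeneous $U$-field $\varphi(x')$ which is positive for $x'\ne0$. Its degree is $\beta-1$ if $m=1$, and is smaller than $\beta-1$ if $m\ge2$. If $m<m_\gamma$, then every homogeneous $U$-field of degree at most $\beta-1$ is a linear combination of $\varphi,\partial_1U,\dots,\partial_mU$.
\end{lemma}
\begin{proof}
Let $w$ be a homogeneous field of degree $d\le\beta-1$. Its difference quotients in $y$ are fields bounded in $L^2_{\rm loc}$, so $\partial_{y_i}w$ is a field of degree $d-1$. By \eqref{lowest} it vanishes. Thus $w=w(x')$. If $m=1$, the fields of this form are spanned by $(x_1)_\pm^{\beta-1}$, and we take $\varphi=|x_1|^{\beta-1}$.

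If $m\ge2$, they correspond to the eigenfunctions of $L=-\Delta+qU^{q-1}$ on $\Sp^{m-1}$, with eigenvalue $d(d+m-2)$. Let $\varphi$ be given by the first eigenfunction. The $\partial_iU$ are $m$ independent eigenfunctions which change sign, with eigenvalue $\mu=(\beta-1)(\beta+m-3)$. It remains to show that $L$ has at most $m+1$ eigenvalues in $(-\infty,\mu]$, counted with multiplicity.

\smallskip
\noindent{\bf Case 1: $m(2\gamma-3)<1$.} This condition is equivalent to $4m/\beta>m-1$. The $(m+2)$-th eigenvalue of $-\Delta$ on $\Sp^{m-1}$ is $2m$. By \eqref{hardy} in dimension $m$ and the min-max principle, the $(m+2)$-th eigenvalue of $L$ is at least
$$
(\beta-2)(\beta+m-2)+\frac{4m}{\beta}=\mu-(m-1)+\frac{4m}\beta>\mu .
$$

\noindent{\bf Case 2: $m=2$ or $m=3$.} By \eqref{second} and the strong maximum principle, $D^2U>0$ in $\R^m\setminus\{0\}$. Hence $\nu=\nabla U/|\nabla U|$ is a diffeomorphism of $\Sp^{m-1}$. The substitution $w=|\nabla U|\,(f\circ\nu)$ turns the quadratic form of $L-\mu$ into
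$$
Q(f)=\int_{\Sp^{m-1}}A(\nabla f,\nabla f)-cf^2,
$$
where $A$ is a smooth positive definite symmetric tensor and $c$ is a smooth function. The coordinate functions are in the kernel of $Q$, that is,
$\operatorname{div}A\cdot\nabla x_i+(c-\operatorname{tr}A)x_i=0$ for all $i$.
So $\operatorname{div}A=0$ and $c=\operatorname{tr}A$.

If $m=2$ then $A$ is constant, and $Q$ has index $1$ and nullity $2$. If $m=3$, then $(\operatorname{tr}A)I-A$ is a positive definite Codazzi tensor on $\Sp^2$. It is therefore of the form $\nabla^2h+hI$ (see \cite{Fe}), where $h$ is the support function of a smooth convex body with positive curvature. Then $Q(f)$ is a negative multiple of the mixed volume of $f$, $f$ and $h$. By Hilbert's theorem \cite[\S52]{BF}, this mixed volume is a quadratic form in $f$ with exactly one positive eigenvalue, whose kernel consists of the linear functions. So $Q$ has index $1$ and nullity $3$.
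\end{proof}

\begin{lemma}\label{three}
Let $U$ be a singular cone, let $d>0$ be different from all its degrees, and put $I(w,r)=r^{-d}\|w\|_r$. Assume that there are $\ell+1$ independent homogeneous $U$-fields of degree smaller than $d$. Then there is $\delta\in(0,1)$ such that, for all solutions $u,\tilde u$ within distance $\delta$ of $U$ in $C(\overline{B_1})$:
\begin{enumerate}
\item if $w$ is a $(u,\tilde u)$-field and $I(w,\frac12)\ge I(w,1)$, then $I(w,\frac14)\ge(1+\delta)I(w,\frac12)$;
\item there is an $(\ell+1)$-dimensional space of $u$-fields in $B_1$ whose nonzero elements satisfy $I(w,\frac12)>I(w,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails for a sequence $\delta_j\to0$, we normalize the fields and apply Lemma \ref{compact}. We obtain a $U$-field with $I(w,\frac12)=1$, $I(w,1)\le1$ and $I(w,\frac14)\le1$. But by \eqref{expansion} the function $I(w,r)^2$ is strictly convex in $\log r$.

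For (2), let $w^0,\dots,w^\ell$ be the given fields, and let $u_j\to U$ in $C(\overline{B_1})$. Let $w^i_j$ be a $u_j$-field with the boundary values of $w^i$, as in Lemma \ref{dirichlet}. Any limit of the $w_j^i$ is a bounded $U$-field which has the boundary values of $w^i$ outside the spine, hence almost everywhere on $\partial B_1$. By subharmonicity it equals $w^i$. So $w^i_j\to w^i$ in $L^2(B_1)$. The quadratic form $I(w,\frac12)^2-I(w,1)^2$ is positive definite on the span of the $w^i$, and so it is on the span of the $w_j^i$ for large $j$.
\end{proof}

The last two lemmas give criteria for uniqueness of blow-ups. Given a singular point of $u$, a vector $e$ and a number $\alpha>0$, consider the condition
\begin{equation}\label{decay}
\int_{B_1\cap\{u_r>b\}}(\partial_eu_r)^2=O(r^\alpha)\quad\text{as }r\to0,\quad\text{for every }b>0.
\end{equation}

\begin{lemma}\label{slice}
Assume that all the blow-ups of $u$ at a singular point have the same spine $E$, of codimension $m\ge2$, and that \eqref{decay} holds for some $\alpha>0$ and all $e\in E$. Then the blow-up is unique.
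\end{lemma}
\begin{proof}
Take the point to be $0$, and put $a(\tau,\theta)=e^{\beta\tau}u(e^{-\tau}\theta,0)$ for $\theta\in\Sp^{m-1}$. For small $r$ the functions $u_r$ are uniformly positive near $\{|x'|=1/2,\ y=0\}$. There they are bounded in every $C^k$, and $\Delta_yu_r=O(r^{\alpha/2})$ by \eqref{decay} and interior estimates for the fields $\partial_eu_r$. With $B=2\beta+m-2$ and $\lambda=\beta(\beta+m-2)$, equation \eqref{eq} reads
$$
a''-Ba'=M(a)+O(e^{-\alpha\tau/2}),\qquad M(a)=-\Delta a-\lambda a+a^q .
$$
Here $M$ is the $L^2$ gradient of $F(a)=\int\frac12|\nabla a|^2-\frac\lambda2a^2+\frac1\gamma a^\gamma$. Since blow-ups are cones, $a'\to0$, and the limit set of $a$ is a compact connected set of positive critical points of $F$.

By the {\L}ojasiewicz--Simon inequality \cite[Theorem 3]{Si}, each positive critical point $a_0$ has a $C^3$ neighborhood on which $|F(a)-F(a_0)|^{1-\sigma}\le C\|M(a)\|_{L^2}$ for some $\sigma\in(0,\frac12)$. So $F$ has a constant value $F_\infty$ on the limit set, and one such inequality holds along $a(\tau)$ for all large $\tau$. Using $L^2$ norms and products, define
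\begin{align*}
H&=F(a)-F_\infty-\tfrac12\|a'\|^2-\eps\langle M(a),a'\rangle+C_0e^{-\alpha\tau},\\
N&=\|a'\|+\|M(a)\|+e^{-\alpha\tau/2}.
\end{align*}
The equation gives $(F(a)-\frac12\|a'\|^2)'\le-\frac B2\|a'\|^2+Ce^{-\alpha\tau}$. Since $\langle M'(a)a',a'\rangle\ge-\lambda\|a'\|^2$, it also gives
$$
\langle M(a),a'\rangle'\ge\tfrac12\|M(a)\|^2-C\|a'\|^2-Ce^{-\alpha\tau}.
$$
Hence $H'\le-cN^2$ if $\eps$ is small and $C_0$ is large. As $H\to0$ we have $H>0$, and moreover $H^{1-\sigma}\le CN$. Thus $(H^\sigma)'\le-cN$, so that $\int^\infty\|a'\|\,d\tau<\infty$ and $a$ converges.
\end{proof}

\begin{lemma}\label{smallrank}
Let $m$ be the least rank of a blow-up of $u$ at the singular point $0$. If $m<m_\gamma$ then the blow-up $U$ is unique. If $m=1$ then in addition $u-U=O(|x|^{\beta+\alpha})$ for some $\alpha>0$.
\end{lemma}
\begin{proof}
Let $k=n-m$. If $k=0$ we apply Lemma \ref{slice}, so let $k\ge1$. Let $\eps(r)$ be the $k$-th smallest singular value of the linear map $e\mapsto\partial_eu_r\in L^2(B_1)$. Equivalently, it is the least norm of a restriction of this map to a $k$-dimensional subspace. Let $E_r$ be spanned by the first $k$ singular vectors. We have $\liminf_{r\to0}\eps(r)=0$.

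We claim that there is $J$ with the following property: if $r\le1/J$ and $\eps(r)\le1/J$, then $\eps(\theta r)\le\eps(r)/2$ for some $\theta\in[1/J,1/2]$. If not, let $r_j$ be a counterexample for $J=j$, and $\eps_j=\eps(r_j)>0$. We may assume that $u_{r_j}\to U$. This cone is invariant along a $k$-dimensional subspace, so it has rank $m$. Let $e_j^1,\dots,e^k_j$ be an orthonormal basis of $E_{r_j}$. By Lemmas \ref{compact} and \ref{low}, along a subsequence,
$$
\eps_j^{-1}\partial_{e^i_j}u_{r_j}\to b_i\varphi+\partial_{\nu_i}U+z_i
$$
locally uniformly in $B_1$, where $b_i\in\R$, $\nu_i\in\R^n$, and only degrees greater than $\beta-1$ occur in $z_i$. For $\tilde e^i_j=e^i_j-\eps_j\nu_i$ the corresponding limit is $b_i\varphi+z_i$.

Suppose that $b_i\ne0$. Suitable multiples of the rescalings of $b_i\varphi+z_i$ converge to $\varphi$, and $U\le C\varphi$ in $\overline{B_1}$. So for some small $\rho$ and large $j$, the solution $v=u_{\rho r_j}$ satisfies $v-\partial_\xi v<\kappa$ in $\overline{B_1}$, where $\xi$ is a multiple of $\tilde e_j^i$. This is an open condition on $\xi$. By Lemma \ref{pos}, $\partial_\xi v\ge0$ in $B_{1/2}$ for an open set of vectors $\xi$. As $v(0)=0$, this contradicts \eqref{nocone}.

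Hence all the $b_i$ vanish. The functions $\theta^{1-\beta}z_i(\theta\,\cdot)$ tend to $0$ in $L^2(B_1)$ as $\theta\to0$, and the $\tilde e^i_j$ are asymptotically orthonormal. So $\eps(\theta r_j)\le\eps_j/2$ for a fixed small $\theta$ and large $j$. This contradiction proves the claim.

Since $\eps(\theta r)\le C_J\eps(r)$ for all $\theta\in[1/J,1]$, iteration gives $\eps(r)=O(r^\alpha)$ for some $\alpha>0$. In particular every blow-up has rank $m$, and by compactness the $(k+1)$-th singular value is bounded below for small $r$. It follows that $\operatorname{dist}(E_r,E_{r'})\le Cr^\alpha$ for $r/2\le r'\le r$. So $E_r$ converges to a subspace $E$, and $\|\partial_eu_r\|_{L^2(B_1)}=O(r^\alpha)$ for $e\in E$. If $m\ge2$ we conclude by Lemma \ref{slice}.

If $m=1$, the only blow-up is $U=c_1|x_1|^\beta$. By subharmonicity $\nabla_yu=O(|x|^{\beta-1+\alpha})$, and on the axis $y=0$ interior estimates give $u''=u^q+O(|x_1|^{\beta-2+\alpha})$. Multiplying by $u'$ and integrating from $0$, we get
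$\frac12(u')^2=\frac1\gamma u^\gamma+O(|x_1|^{2\beta-2+\alpha})$.
Therefore $(u^{1/\beta})'=c_1^{1/\beta}\operatorname{sign}x_1+O(|x_1|^\alpha)$ on the axis, and the expansion follows.
\end{proof}

\section{Proof of Theorem \ref{unique}}

The proof is a dimension count. The position of a singularity depends on $\ell$ parameters, while its presence imposes at least $\ell+1$ conditions on the solution. In the first step we sort the singularities into countably many classes. In the second we check that the $\ell+1$ conditions are independent as conditions on the boundary values. In the third we pass from the linearized problem to the nonlinear one. We fix a random datum, and write $P_N$ for the span of $g_1,\dots,g_N$.

\medskip
\noindent{\bf First Step.} We define a countable family of \emph{models}. Each consists of a cone $U$, numbers $d,\ell,\delta$ as in Lemma \ref{three}, and a smooth family $(A_a)_{a\in\R^\ell}$ of isometries of $\R^n$.

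Let $U$ have rank $m\ge2$. By Lemma \ref{low}, the $n+1$ independent fields
$$
\varphi,\quad\partial_1U,\dots,\partial_mU,\quad y_1\varphi,\dots,y_{n-m}\varphi
$$
have degree smaller than $\beta$. Choose $d<\beta$ greater than every degree of $U$ below $\beta$. Take $\ell=n$ and $A_ax=a+x$, and let $\delta$ be given by Lemma \ref{three}. By separability, countably many of the open balls with center $U$ and radius $\delta$ in $C(\overline{B_1})$ cover all the singular cones of rank at least $2$. We keep only the corresponding models.

For $U=c_1|x_1|^\beta$, the $2n$ fields
$$
(x_1)_\pm^{\beta-1},\qquad y_i\,(x_1)_\pm^{\beta-1}\quad(1\le i\le n-1)
$$
have degree at most $\beta$. We let $d$ run through a sequence which decreases to $\beta$ and avoids the degrees of $U$. Take $\ell=2n-1$ and $A_ax=z+R_\sigma x$ for $a=(z,\sigma)\in\R^n\times\R^{n-1}$. Here $R_\sigma=\exp(\sigma\otimes e_1-e_1\otimes\sigma)$ with $\sigma\in e_1^\perp$, so that $R_\sigma e_1$ runs through all unit vectors. Again $\delta$ is given by Lemma \ref{three}.

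For each model and each rational $r_0\in(0,1)$, let $Z$ be the set of pairs $(a,g)\in\R^\ell\times X_+$ such that $|a|\le1/r_0$, $A_a(B_{2r_0})\subset\Omega$, and
\begin{equation}\label{class}
|u_g(A_ax)-U(x)|\le\min\{\delta|x|^\beta,|x|^d\}\qquad\text{for }|x|\le r_0 .
\end{equation}
These sets are closed in $\R^\ell\times X_+$. If $u_g$ has a singular point with a unique blow-up, then $(a,g)$ belongs to one of them for some $a$. For rank at least $2$ this is clear because $d<\beta$, and for rank $1$ it follows from Lemma \ref{smallrank}.

Fix one such set $Z$. By \eqref{class}, Lemma \ref{three} applies to the solutions $u_g\circ A_a$, $(a,g)\in Z$, at every scale $r\le r_0$. Iterating its first part, we see that every field $w$ in $B_r$ associated with a pair of these solutions satisfies
\begin{equation}\label{growth}
I(w,r/2)>I(w,r)\quad\Longrightarrow\quad I(w,2^{-i}r)\ \text{increases strictly to }\infty .
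\end{equation}
If $w$ is the difference of two of these solutions, then $I(w,r)\le2$ by \eqref{class}. Consequently
\begin{equation}\label{pair}
I(w,2^{-i}r_0)\le I(w,r_0)\qquad\text{for all }i\ge0 .
\end{equation}

\medskip
\noindent{\bf Second Step.} Fix $(\bar a,\bar g)\in Z$, and let $v=u_{\bar g}\circ A_{\bar a}$. For $(b,h)\in\R^\ell\times X$ define the $v$-field
$$
w_{b,h}=\frac{d}{d\eps}\Big|_{\eps=0}u_{\bar g}\circ A_{\bar a+\eps b}+\psi_h\circ A_{\bar a},
$$
where $\psi_h$ is taken with respect to $u_{\bar g}$.

\begin{claim}\label{count}
For some $N$, the vector space
$$
Y=\{(b,h)\in\R^\ell\times P_N:\ \sup\nolimits_i I(w_{b,h},2^{-i}r_0)<\infty\}
$$
has dimension smaller than $\dim P_N$.
\end{claim}
\begin{proof}
By Lemma \ref{three}(2) and \eqref{growth}, there is an $(\ell+1)$-dimensional space of $v$-fields in $B_{r_0}$ whose nonzero elements satisfy $I(w,\rho/2)>I(w,\rho)$ for every $\rho=2^{-i}r_0$. Fix one such $\rho$ to which Lemma \ref{runge} applies, and approximate a basis of this space in $L^2(B_\rho)$ by fields $w_{0,h}$ with $h\in\bigcup_NP_N$. We obtain an $(\ell+1)$-dimensional subspace $P'$ of some $P_N$ such that $I(w_{0,h},\rho/2)>I(w_{0,h},\rho)$ for all $h\in P'\setminus\{0\}$. By \eqref{growth}, $Y$ meets $\{0\}\times P'$ only at the origin. Hence $\dim Y\le\ell+\dim P_N-(\ell+1)$.
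\end{proof}

\noindent{\bf Third Step.} Give $\R^\ell\times P_N$ a Euclidean norm, and let $\pi$ be the orthogonal projection onto $Y$.

\begin{claim}\label{graph}
There is a closed neighborhood $\cN$ of $(\bar a,\bar g)$ in $Z$ such that
$$
|(\tilde a-a,\tilde g-g)|\le2\,|\pi(\tilde a-a,\tilde g-g)|
$$
whenever $(a,g),(\tilde a,\tilde g)\in\cN$ and $\tilde g-g\in P_N$.
\end{claim}
\begin{proof}
Otherwise there are pairs $(a_j,f_j)$, $(\tilde a_j,\tilde f_j)$ in $Z$ which converge to $(\bar a,\bar g)$ and violate the inequality. Let $\eps_j$ be the norm of their difference. We may assume that $\eps_j^{-1}(\tilde a_j-a_j,\tilde f_j-f_j)$ converges to a unit vector $(b,h)\notin Y$. Write
$$
\frac{u_{\tilde f_j}\circ A_{\tilde a_j}-u_{f_j}\circ A_{a_j}}{\eps_j}
=\frac{u_{\tilde f_j}-u_{f_j}}{\eps_j}\circ A_{\tilde a_j}+\frac{u_{f_j}\circ A_{\tilde a_j}-u_{f_j}\circ A_{a_j}}{\eps_j}.
$$
By Lemma \ref{dirichlet} and the $C^1_{\rm loc}$ convergence of $u_{f_j}$, this tends to $w_{b,h}$ uniformly in $B_{r_0}$. Inequality \eqref{pair} passes to the limit, so $(b,h)\in Y$, a contradiction.
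\end{proof}

Let $\cB_\cN$ be the projection of $\cN$ to $X_+$. It is closed, because $a$ is bounded on $Z$. By Claim \ref{graph}, for each $g\in X$ the set $\{h\in P_N:g+h\in\cB_\cN\}$ is a Lipschitz image of a subset of $Y$. By Claim \ref{count} it is Lebesgue-null in $P_N$. Conditioning on the $\xi_i$ with $i>N$, we see that $\cB_\cN$ has probability zero. By separability, countably many neighborhoods $\cN$ cover all the sets $Z$. The union $\cB$ of the corresponding sets $\cB_\cN$ has the required property. \qed

\section{Proof of Theorem \ref{nonunique}}

Write $u^t=u_{g+t}$ for $t>-\min g$, and put
$$
S=\bigcup_t\Sigma(u^t),\qquad T(x)=\sup\{t:u^t(x)=0\}.
$$
We will see that $T$ is semiconcave and that the points of $S$ are critical for it. Then we will show that $S$ can accumulate only in directions which satisfy \eqref{decay}. At a point with several blow-ups there are few such directions, and this will allow us to apply a Morse--Sard theorem for $C^{1,1}$ functions.

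\medskip
\noindent{\bf First Step.}

\begin{claim}\label{semi}
Let $x_0\in\Sigma(u^{t_0})$. Then $T(x_0)=t_0$, the function $T$ is Lipschitz near $x_0$, and
\begin{equation}\label{crit}
T(y)\le T(x)+C|y-x|^2\qquad\text{for all $x\in S$ and $y$ near $x_0$.}
\end{equation}
In particular $|T(x)-T(y)|\le C|x-y|^2$ for all $x,y\in S$ near $x_0$.
\end{claim}
\begin{proof}
We only consider parameters close to $t_0$. In a fixed collar of $\partial\Omega$ the $u^t$ are uniformly positive. The quotients $(u^{t'}-u^t)/(t'-t)$ take values in $[0,1]$, equal $1$ on $\partial\Omega$, and have bounded Laplacian in this collar. So there is a smooth domain $\Omega'\Subset\Omega$, containing the dead cores, such that near $\partial\Omega'$ these quotients are at least $1/2$ and are bounded in $C^1$, and the $u^t$ are bounded in $C^2$.

For small $h\in\R^n$ we then have $u^{t-C|h|}(\cdot+h)\le u^t$ on $\partial\Omega'$, and hence in $\Omega'$. That is, $u^t(x)=0$ implies $u^{t-C|h|}(x+h)=0$. Since $x_0$ is not an interior point of $\{u^{t_0}=0\}$, it follows that $T(x_0)=t_0$, and that $T$ is Lipschitz near $x_0$. Note that $u^t(x)=0$ if and only if $t\le T(x)$.

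Let $\bar x\pm h$ be two points near $x_0$. Put $t_\pm=T(\bar x\pm h)$, $\bar t=(t_++t_-)/2$, and
\begin{equation}\label{average}
\bar u=\tfrac12\big(u^{t_+}(\cdot+h)+u^{t_-}(\cdot-h)\big).
\end{equation}
By concavity, an average of two solutions is a supersolution. So $\Delta\bar u\le\bar u^q$, and also $\frac12(u^{t_+}+u^{t_-})\ge u^{\bar t}$. As $|t_+-t_-|\le C|h|$, Taylor's formula gives $\bar u\ge u^{\bar t}-C|h|^2$ on $\partial\Omega'$. By comparison,
\begin{equation}\label{below}
\bar u\ge u^\tau\ \text{ in }\Omega',\qquad\text{where }\tau=\bar t-C_1|h|^2 .
\end{equation}
Since $\bar u(\bar x)=0$, we get $T(\bar x)\ge\tau$. Therefore $T-C_1|\cdot|^2$ is concave near $x_0$.

Suppose that a one-sided directional derivative of $T$ at $x\in S$ were positive. As $T$ is Lipschitz, we would have $T>T(x)$ on a truncated open cone with vertex $x$, against \eqref{nocone}. So all these derivatives are nonpositive, and \eqref{crit} follows by concavity.
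\end{proof}

\noindent{\bf Second Step.} We now use the fact that the $q$-th power is \emph{strictly} concave. Recall the number $\alpha_0$ from \eqref{lowest}.

\begin{claim}\label{tangent}
Let $x_0\in\Sigma(u)$, where $u=u^{t_0}$, and assume that no blow-up of $u$ at $x_0$ has rank $1$. If $x_j\in S\setminus\{x_0\}$, $x_j\to x_0$ and $(x_j-x_0)/|x_j-x_0|\to e$, then $e$ satisfies \eqref{decay} with $\alpha=\alpha_0$.
\end{claim}
\begin{proof}
Assume that $x_0=0$. Let $\psi$ be the $u$-field with boundary values $1$, and let $d=\beta-2+\alpha_0$. For small $r$ we have $I(\psi,r/2)\le I(\psi,r)$. Indeed, otherwise Lemma \ref{compact} would give a field on a cone with $I(w,\frac12)=1\ge I(w,1)$, which is excluded by \eqref{lowest} and \eqref{expansion}. By subharmonicity,
\begin{equation}\label{psi}
\psi(x)=O(|x|^{\beta-2+\alpha_0}).
\end{equation}

Define $\bar u_j$ and $\tau_j$ by \eqref{average} and \eqref{below} with $\bar x=h=x_j/2$, and let $\eps_j=|x_j|/2$. By Claim \ref{semi}, both $T(x_j)$ and $\tau_j$ are $t_0+O(\eps_j^2)$, and $T(x_j/2)<\tau_j+C_2\eps_j^2$ for a constant $C_2$. Set
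$$
v_j=u^{\tau_j+C_2\eps_j^2},\qquad p_j=\frac{\bar u_j-u^{\tau_j}}{\eps_j^2},\qquad w_j=\frac{\bar u_j-v_j}{\eps_j^2}.
$$
Then $p_j\ge0$ by \eqref{below}, $p_j-w_j\to C_2\psi$ locally uniformly by Lemma \ref{dirichlet}, and
\begin{equation}\label{negative}
w_j(x_j/2)<0 .
\end{equation}
Moreover $w_j\ge0$ on $\{v_j=0\}$, and $\Delta w_j\le qv_j^{q-1}w_j$ in $\{v_j>0\}$ by concavity.

The two functions averaged in \eqref{average} differ by $2\eps_j\partial_eu+o(\eps_j)$. By Taylor's formula we have, locally uniformly in $\{u>0\}$,
$$
-\Delta p_j+V_jp_j=F_j\ge0,\qquad V_j\to qu^{q-1},\qquad F_j\to\tfrac12q(1-q)u^{q-2}(\partial_eu)^2 .
$$

It is enough to prove \eqref{decay} for a fixed $b\in(0,\kappa/4)$. For small $r$ let
$$
K_r=\overline{B_1}\cap\{u_r\ge b\},\qquad\Theta(r)=\int_{K_r}(\partial_eu_r)^2 .
$$
Each blow-up $U$ has rank at least $2$. So there is a smooth \emph{connected} open set $D\Subset B_2\cap\{U>0\}$ which contains $\overline{B_1}\cap\{U\ge b/2\}$. For any constant $C>0$, the Dirichlet Green function of $-\Delta+C$ in $D$ has a positive lower bound on pairs of points of this compact set. If $u_r$ is close to $U$, we can therefore bound the nonnegative supersolution $r^{2-\beta}p_j(r\,\cdot)$ from below by a Green potential, and we get
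\begin{equation}\label{gain}
\liminf_{j\to\infty}\ \min_{K_r}\ r^{2-\beta}p_j(r\,\cdot)\ \ge\ c_b\,\Theta(r).
\end{equation}
The set of blow-ups is compact, so \eqref{gain} holds for all small $r$ with a single constant $c_b>0$.

By \eqref{psi} we can choose $\Lambda=cr^{-\alpha_0}$, with $c>0$ independent of $r$, such that $\Lambda r^{2-\beta}C_2\psi(r\,\cdot)\le\kappa/4$ in $B_1$. Consider
$$
z_j=r^{-\beta}v_j(r\,\cdot)-\Lambda r^{2-\beta}w_j(r\,\cdot).
$$
For fixed $r$ and large $j$ we have $z_j\le\kappa$ on $B_1\setminus K_r$. If
\begin{equation}\label{toolarge}
\Lambda c_b\Theta(r)\ge\sup\nolimits_{B_1}u_r ,
\end{equation}
then by \eqref{gain} we also have $z_j\le\kappa$ on $K_r$. Lemma \ref{pos} then gives $w_j\ge0$ in $B_{r/2}$, which contradicts \eqref{negative} for large $j$. So \eqref{toolarge} is false for all small $r$, and $\Theta(r)=O(r^{\alpha_0})$.
\end{proof}

\noindent{\bf Third Step.} Let $S'$ be the set of those $x\in S$ at which $u^{T(x)}$ has more than one blow-up. By Lemma \ref{smallrank}, all blow-ups at such a point have rank at least $m_\gamma$. So we may assume that $m_\gamma\le n$.

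For $x\in S'$, let $E_x$ be the vector space of all $e$ which satisfy \eqref{decay} with $\alpha=\alpha_0$. It is contained in the spine of every blow-up at $x$. By Lemma \ref{slice} it cannot be equal to all of these spines. Hence
$$
\dim E_x\le n-m_\gamma-1\le k,\qquad\text{where }k=\max\{2,\,n-n_\gamma+2\}.
$$
By Claim \ref{tangent}, there are an integer $i$ and a $k$-plane $\Pi$, taken from a fixed countable dense family, such that $|y-x|\le2|\pi_\Pi(y-x)|$ for all $y\in S\cap B_{1/i}(x)$. Here $\pi_\Pi$ is the orthogonal projection. We group the points of $S'$ according to $(i,\Pi)$, split each group into countably many sets of small diameter, and use Claim \ref{semi}. In this way $S'$ becomes a countable union of sets $\Phi(A)$, where $A\subset\R^k$, $\Phi:A\to\R^n$ is Lipschitz, and
$$
|T(\Phi(a))-T(\Phi(a'))|\le C|a-a'|^2\qquad\text{for }a,a'\in A .
$$
By Whitney's extension theorem for $C^{1,1}$ functions, there is $f\in C^{1,1}(\R^k)$ with $f=T\circ\Phi$ and $\nabla f=0$ on $A$.

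We now use the following form of the Dubovitski\v{\i}--Sard theorem, which is a special case of \cite[Theorem 1.8]{AFG}; see also \cite{HZ}, and \cite{Ba} for $k=2$.
\begin{quote}
\emph{If $k\ge2$ and $f\in C^{1,1}(\R^k)$, then $\cH^{k-2}(\{\nabla f=0\}\cap f^{-1}(t))=0$ for almost every $t\in\R$.}
\end{quote}
It follows that $\cH^{k-2}(S'\cap\{T=t\})=0$ for almost every $t$. Since $k-2=\max\{0,n-n_\gamma\}$ and $\cH^0$ is the counting measure, the proof is complete. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

The set $\Sigma(u_g)$ is compact and depends upper semicontinuously on $g\in X_+$. Indeed, the dead cores stay away from $\partial\Omega$, locally uniformly in $g$. A limit of free boundary points is a free boundary point by \eqref{nondeg}, and a limit of singular points cannot be regular by Theorem \ref{known}(3). So $\cG$ is open if $n\le n_\gamma$. If $n>n_\gamma$, the Hausdorff content $\cH^{n-n_\gamma}_\infty(\Sigma(u_g))$ is upper semicontinuous in $g$, and its zero set $\cG$ is a $G_\delta$.

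Take a random datum, and let $\cB$ be given by Theorem \ref{unique}. By Theorem \ref{nonunique}, for each $g\in X_+$ we have $g+t\in\cG\cup\cB$ for almost every $t>-\min g$. Recall that $g_1$ is a nonzero constant. Conditioning on $\xi_2,\xi_3,\dots$, we find that $\cG\cup\cB$ has probability one. Hence so does $\cG$.

Finally, given $g_0$, we may take the $g_i$ to be the restrictions of the monomials, multiplied by positive coefficients as small as we wish. So $g_0+h\in\cG$ for some smooth $h$ which is arbitrarily small in $C^\infty(\partial\Omega)$. This proves Theorem \ref{main} and, in view of Theorem \ref{known}(3), Corollary \ref{cor}. \qed

\section{Examples and relations to other work}

Let us first see that exceptional data exist, and that their singular sets can be large.

\begin{example}\label{extinction}
Assume that $u_g$ has a nonempty dead core. For large $t$ the solution $u_{g+t}$ is positive, since $\Delta u_{g+t}\le(\max g+t)^q$. So there is a last $t_*$ for which $u_{g+t_*}$ has a dead core. By Theorem \ref{known}(3), none of its free boundary points is regular. Thus the exceptional data cannot be avoided in one-parameter families.
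\end{example}

\begin{example}\label{annulus}
Let $\Omega$ be an annulus and $g$ a small constant, so that $u_g$ has a dead core by \eqref{nondeg}. The dead core of $u_{g+t_*}$ is rotationally invariant, and by the previous example its whole boundary is singular. So $\Sigma(u_{g+t_*})$ contains an $(n-1)$-dimensional sphere.
\end{example}

The results of \cite{FRS, FY1, FY2} concern almost every member of a given monotone family. The same is true of Theorem \ref{nonunique}, but Theorem \ref{unique} uses more parameters. We do not claim that for every $g$ the free boundary of $u_{g+t}$ is smooth for almost every $t$.

Several of our tools are known, or are adaptations of known arguments. The convexity of blow-ups for $\gamma>1$ goes back to \cite{AP, Bo}. Lemma \ref{pos} is a version of the directional monotonicity argument for the obstacle problem \cite{Ca}. Lemma \ref{runge} is the duality argument of Lax and Malgrange, and obtaining semiconcavity by averaging translates is also classical. Lemma \ref{three}(1) is a three-annulus lemma in the manner of Simon, and Lemma \ref{slice} follows \cite{Si}. Our understanding is that uniqueness of blow-ups for $1<\gamma<3/2$, and for $n\le4$, has been obtained by Carducci and Tortone \cite{CT} through epiperimetric inequalities. We therefore claim no novelty for Lemmas \ref{low} and \ref{smallrank}, or for the threshold $3/2$ in that context.

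For minimal hypersurfaces, the growth of Jacobi fields is used to remove singularities in \cite{HS, CMSW}. Splitting the singular solutions into countably many classes, and then applying a Sard--Smale argument to each class, is the strategy of Li and Wang \cite{LW} for isolated singularities. Section 3 is in the same spirit. It works for non-isolated singularities because the potential in our linearized equation is repulsive, so that fields cannot concentrate near the singular set (Lemma \ref{compact}).

By Theorem \ref{unique}, generic smoothness for all $n$ and all $\gamma\in(1,2)$ would follow from uniqueness of blow-ups. By Lemma \ref{smallrank}, the only points left are those at which every blow-up has rank at least $m_\gamma$.

\end{document}
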